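\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=28mm]{geometry}

\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ZG}{\bb Z^{Gr}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\nis}{\mathrm{nis}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cor}{\rightsquigarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}

\begin{document}

\title{Grayson's motivic complexes over arbitrary schemes}
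\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Algebraic $K$-theory, motivic spectral sequence, rigidity}
\subjclass[2020]{14F42, 19E08, 19E15}

\begin{abstract}
Grayson's complexes of commuting automorphisms are defined for every commutative ring, and Suslin identified them with the motivic complexes of smooth varieties. It is proved that, with coefficients $\bb Z/m$, they have the same cohomology on a henselian local $\bb Z[1/m]$-algebra and on its residue field. As an application, they satisfy the Beilinson--Lichtenbaum conjecture on all $\bb Z[1/m]$-schemes. It is also shown that the Grayson tower gives a spectral sequence from motivic cohomology to $K$-theory, with coefficients $\bb Z/m$, for every noetherian $\bb Z[1/m]$-scheme of finite dimension. Mixed characteristic and singularities are allowed.
\end{abstract}

\maketitle
\thispagestyle{empty}\pagestyle{plain}
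\tableofcontents

\section{Introduction}

Grayson~\cite{Gr} filtered the $K$-theory of a regular ring by means of projective modules with commuting automorphisms. He proposed the layers $\ZG(q)$ of this filtration as Beilinson's motivic complexes. Their definition uses only linear algebra, is strictly functorial and makes sense for every commutative ring. For smooth schemes over a field, Suslin~\cite{Sus} proved that $\ZG(q)$ is Nisnevich locally the motivic complex $\bb Z(q)$. In the same setting Garkusha and Panin realized the Grayson tower in their category of $K$-motives~\cite{GP} and identified it with the slice tower~\cite{GP2}.

Motivic cohomology has since been constructed for all quasi-compact quasi-separated schemes~\cite{BEM,Bou,EM}, by other methods. As far as we know, the complexes $\ZG(q)$ of arbitrary weight have not been identified for any ring of mixed characteristic, nor for singular rings in general. In this paper we identify them on all schemes, with finite coefficients prime to the residue characteristics.

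The main result is a rigidity theorem. If $R$ is a henselian local ring with residue field $k$ and $m$ is invertible in $R$, then (see Theorem~\ref{main})
   $$\ZG(q)(R)/m\xrightarrow{\ \sim\ }\ZG(q)(k)/m,\quad q\geq0.$$
This refines, weight by weight, Gabber's rigidity theorem for the $K$-theory of henselian local rings~\cite{Ga1}, and it gives a new proof of that theorem. We deduce that on every $\bb Z[1/m]$-scheme there is a quasi-isomorphism of complexes of Nisnevich sheaves (see Theorem~\ref{BL})
   $$\ZG(q)/m\simeq\tau^{\leq q}R\epsilon_*\mu_m^{\otimes q},$$
where $\epsilon$ maps the \'etale site to the Nisnevich site. Thus Grayson's complexes have the property that Beilinson and Lichtenbaum required of motivic complexes. Their cdh-hypercohomology is the motivic cohomology of~\cite{BEM} with coefficients $\bb Z/m$, and it is the second page of a Grayson spectral sequence converging to $K_*(X;\bb Z/m)$ (see Theorem~\ref{ss}).

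The difficulty is that varieties of commuting matrices are singular. Commuting automorphisms need not lift along henselian surjections, so one cannot reduce to smooth algebras as one does for $K$-theory. We never lift them. Instead we introduce an intermediate complex, in which the algebraic simplices over $R$ are henselized along their closed fibres. It agrees with $\ZG(q)(R)$ modulo $m$ by an argument with relative Picard groups (Theorem~\ref{tube}). It agrees with $\ZG(q)(k)$ after inverting the characteristic by an induction on the weight (Theorem~\ref{fibre}), in which only monic polynomials have to be lifted.

Several ideas are borrowed. Rigidity arguments with relative Picard groups go back to \cite{Sus1,GT,Ga1,SV}. The cancellation operator is Voevodsky's~\cite{Voe1}. The induction on the weight through semilocal simplices is Suslin's~\cite{Sus}; see also~\cite{BF}. Henselizations along a closed fibre are used in motivic homotopy theory in~\cite{MV,DKO}. The comparison of stable categories of motives over a general base, studied in~\cite{CD,Zh}, is a different question: no motivic localization or stabilization is applied to the complexes here. We do not obtain an integral comparison theorem. What remains open is stated in the last section.

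All rings below are commutative and unital. For a complex or a spectrum $C$ we write $C/m$ for the cone of multiplication by $m$.

\section{Grayson's complexes and homotopy functors}

Let $B$ be a ring and $q\geq0$. Denote by $\cc P_q(B)$ the additive category of tuples $(P,\theta_1,\ldots,\theta_q)$, where $P$ is a finitely generated projective $B$-module and the $\theta_i$ are commuting automorphisms of $P$. Let $K_0^\oplus$ be the Grothendieck group with respect to direct sums. Put $B[\Delta^n]=B[t_0,\ldots,t_n]/(t_0+\cdots+t_n-1)$.

\begin{defs}
Let $F_q(B)$ be the quotient of $K_0^\oplus(\cc P_q(B))$ by the classes of the tuples with $\theta_i=1$ for some $i$. Let $G_q(B)$ be the chain complex of the simplicial abelian group $F_q(B[\Delta^\bullet])$. The {\it Grayson complex\/} of weight $q$ is $\ZG(q)(B)=G_q(B)[-q]$.
\end{defs}

The operations replacing $\theta_i$ by $1$ are commuting idempotents, so $F_q(B)$ is naturally a direct summand of $K_0^\oplus(\cc P_q(B))$. Tensor products of modules give pairings $G_q\otimes G_{q'}\to G_{q+q'}$. We shall use the following two results.

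\begin{thm}[Grayson~\cite{Gr}, see also {\cite[section~7]{GP}}]\label{grayson}
There is a tower of spectra $\cdots\to W^1(B)\to W^0(B)$, natural in the ring $B$, with cofibre sequences
   $$W^{q+1}(B)\to W^q(B)\to\ZG(q)(B)[2q].$$
The spectrum $W^q(B)$ is $(q-1)$-connected, and $W^0(B)\simeq|K_{\geq0}(B[\Delta^\bullet])|$, where $K_{\geq0}$ is connective $K$-theory.
\end{thm}

\begin{thm}[Suslin~\cite{Sus}]\label{suslin}
For every field $k$, the map taking a module to its cycle is a quasi-isomorphism from $\ZG(q)(k)$ to the Suslin--Voevodsky complex $\bb Z(q)(k)$.
\end{thm}

This map is compatible with field extensions and products.

Fix a ring $R$. A {\it correspondence\/} $M:B'\cor B$ between $R$-algebras is a $B\otimes_RB'$-module which is finitely generated and projective over $B$. These are the bimodules of~\cite{GP}, taken over $R$. They are composed by tensor product, and a homomorphism $B'\to B$ is regarded as the correspondence $B$. The functor $M\otimes_{B'}-$ induces a map $F_q(B')\to F_q(B)$.

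\begin{defs}
A {\it homotopy functor\/} $H$ assigns an abelian group $H(B)$ to each $R$-algebra $B$, and a homomorphism $[M]:H(B')\to H(B)$ to each isomorphism class of correspondences $M:B'\cor B$, in such a way that:
\begin{itemize}
\item[(a)] identities and composition are preserved, and $[M\oplus M']=[M]+[M']$;
\item[(b)] $H$ commutes with filtered colimits of $R$-algebras;
\item[(c)] $H(B)\to H(B[s])$ is bijective for all $B$.
\end{itemize}
\end{defs}

By (a), $H$ preserves finite products. By (c), the two ends $s=0$ and $s=1$ of a correspondence $B'\cor B[s]$ induce the same map. For a monotone map $\tau:[n]\to[1]$ put $s_\tau=\sum_{\tau(i)=1}t_i\in R[\Delta^n]$.

\begin{lem}\label{prism}
Let $S^\bullet$ be a simplicial $R[\Delta^\bullet]$-algebra and let $\Phi$ be a functor from $R$-algebras to abelian groups. The evaluations $\Phi(S^\bullet[s])\to\Phi(S^\bullet)$ at $s=0,1$ are homotopic, and $\Phi(S^\bullet)\to\Phi(S^\bullet[\Delta^r])$ is a homotopy equivalence for every $r$.
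\end{lem}

\begin{proof}
The substitutions $s\mapsto s_\tau$ form a simplicial homotopy between the evaluations. For the second claim write $B[\Delta^r]=B[x_1,\ldots,x_r]$. Apply the first claim to $\Phi(-[\Delta^r])$ and compose with the substitution $x_i\mapsto sx_i$.
\end{proof}

In particular the homology groups of $G_q$ and of $G_q/m$ are homotopy functors.

\begin{lem}\label{exact}
Let $H$ be a homotopy functor. If $0\to M'\to M\to M''\to0$ is an exact sequence of correspondences $B'\cor B$, then $[M]=[M']+[M'']$.
\end{lem}

\begin{proof}
The sequence splits over $B$. Hence $M'[s]+sM[s]\subset M[s]$ is a correspondence $B'\cor B[s]$. Its ends are $M'\oplus M''$ and $M$.
\end{proof}

Let $f\in B[x]$ be monic. Call a square matrix $P$ over $B[x]$ {\it $f$-admissible\/} if it is a monic matrix polynomial and is invertible modulo $f$. Then $\coker P$ is a free $B$-module of finite rank on which $f$ acts surjectively, hence bijectively. So it is a correspondence $B[x,1/f]\cor B$. We denote the induced map by $[P]$.

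\begin{lem}\label{monic}
Let $P,Q$ be $f$-admissible matrices of the same size. Then $[PQ]=[P]+[Q]$. If $P$ and $Q$ have the same degree and are congruent modulo $f$, then $[P]=[Q]$.
\end{lem}

\begin{proof}
There is an exact sequence $0\to\coker Q\to\coker PQ\to\coker P\to0$. In the second case $sP+(1-s)Q$ is $f$-admissible over $B[s]$.
\end{proof}

\section{Henselian simplices}

From now on $R$ is a henselian local ring with maximal ideal $\mm$ and residue field $k$, and $p$ is the characteristic exponent of $k$. For an $R$-algebra $B$ we put $\bar B=B/\mm B$ and write $B^h$ for the henselization of the pair $(B,\mm B)$. It is the filtered colimit of the \'etale $B$-algebras $A$ with $\bar A=\bar B$.

We use the standard properties of henselian pairs~\cite{Stacks}. All closed points of $\spec B^h$ lie in $\spec\bar B$. An integral algebra over $B^h$ is henselian along $\mm$. Reduction modulo $\mm$ is bijective on idempotents and on isomorphism classes of finitely generated projective modules. If $B$ is noetherian of finite dimension, then so is $B^h$.

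\begin{defs}
Let $G_q^h(B)$ be the chain complex of $F_q(B[\Delta^\bullet]^h)$. There are natural maps
   $$G_q(B)\to G^h_q(B)\to G_q(\bar B).$$
Denote the cone of the second one by $C_q(B)$. A homotopy functor $H$ is {\it henselian\/} if $H(B)\to H(B^h)$ is bijective for all $B$.
\end{defs}

\begin{lem}\label{hens}
The homology groups of $G^h_q$ and $C_q$ are henselian homotopy functors. The complex $C_0(B)$ is acyclic for every $B$.
\end{lem}

\begin{proof}
Let $M:B'\cor B$ be a correspondence. The images of $B^h$ and $B'$ in $\End_{B^h}(M\otimes_BB^h)$ generate a commutative ring which is integral over $B^h$, hence henselian along $\mm$. So the action of $B'$ extends uniquely to $(B')^h$. Applied to $M[\Delta^n]$, this gives an action of correspondences on $G_q^h$ which is compatible with composition and with reduction modulo $\mm$.

Henselization commutes with filtered colimits, and $B^h[\Delta^n]^h=B[\Delta^n]^h$. Homotopy invariance follows from Lemma~\ref{prism}. Finally, $F_0=K_0$ and $K_0(B[\Delta^n]^h)=K_0(\bar B[\Delta^n])$.
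\end{proof}

Our next aim is to compare $G_q(R)$ with $G^h_q(R)$. In the following proposition the two sections are not assumed to agree modulo $\mm$.

\begin{prop}\label{curve}
Let $m$ be invertible in $R$ and let $H$ be a homotopy functor with $mH=0$. Let $B=B^h$ be a noetherian $R$-algebra of finite dimension $d$ with $\Pic B=0$. Let $C$ be an affine scheme, \'etale over $\bb A^1_B$, such that $C\otimes_B\bar B\to\bb A^1_{\bar B}$ is an isomorphism. Then any two sections $\sigma_0,\sigma_1$ of $C\to\spec B$ induce the same map $H(\cc O(C))\to H(B)$.
\end{prop}

\begin{proof}
We first find a compactification with finite boundary, by contracting the superfluous components of the closed fibre (compare~\cite[section~6.7]{BLR}). By Zariski's main theorem $C$ is open in a scheme $X$ finite over $\bb P^1_B$. We regard $\sigma_0$ as a Cartier divisor on $X$. Since $\sigma_0$ is affine, the maps
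   $$H^1(X,\cc O((n-1)\sigma_0))\to H^1(X,\cc O(n\sigma_0))$$
are surjective. These are finitely generated $B$-modules, so the maps are bijective for large $n$. For such $n$ every section of $\cc O(n\sigma_0)|_{\sigma_0}$ lifts to $X$, and this line bundle is trivial because $\Pic B=0$. We obtain a morphism $\phi:X\to\bb P^1_B$ with $\phi^{-1}(\infty)=n\sigma_0$.

Let $X\to X'\to\bb P^1_B$ be the Stein factorization of $\phi$. Let $C'\subset C$ be the open set of points which are isolated in their $\phi$-fibres. Then $C'$ is an open subscheme of $X'$ and is its own preimage in $X$~\cite[4.4.1]{EGA}. It contains $\sigma_0$, and $\sigma_0$ is ample on $X'$.

Let $b\in\spec\bar B$. The function $\phi$ is not constant on the affine line $C_b$, so $C_b\subset C'$. Every irreducible component of $X_b$ other than the closure of $C_b$ misses $\sigma_0$, so it is mapped to a point of $X'$. Hence the reduced closed subscheme $D=X'\setminus C'$ has finite fibres over $\spec\bar B$. Now $D$ is proper over $B$, and $\spec\bar B$ contains all closed points of $\spec B$. Therefore $D$ is finite over $B$. For the same reason $\sigma_1$ lies in $C'$.

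Choose a power $e$ of $m$ such that $m$ divides $\binom ej$ for $1\leq j\leq d+1$. Let $\Pic(X',D)$ be the group of line bundles on $X'$ with a trivialization on $D$, and let $\iota:C'\to X'$ be the inclusion. The Kummer sequence gives an embedding
   $$\Pic(X',D)/e\hookrightarrow H^2_\et(X',\iota_!\mu_e).$$
Gabber's proper base change theorem for henselian pairs~\cite{Ga2} says that the cohomology of a torsion sheaf on the proper $B$-scheme $X'$ does not change on restriction to $X'\otimes_B\bar B$. So the group on the right is $H^2_c(\bb A^1_{\bar B},\mu_e)=H^0(\spec\bar B,\bb Z/e)$. All sections of $C'$ have the same class there, namely the cycle class of a point in each geometric fibre. Consequently
   $$\cc O(\sigma_1-\sigma_0)\cong L^{\otimes e}\quad\text{in }\Pic(X',D)$$
for some $L$.

For large $r$ there is a section $g$ of $L(r\sigma_0)$ which restricts to the given trivialization on $D$. Its zero scheme $E$ is proper over $B$ and lies in the affine scheme $C$, so it is finite over $B$. It is locally cut out by one equation in a smooth relative curve, so it is a relative Cartier divisor. In particular it is finite locally free over $B$.

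The divisors $\sigma_1+er\sigma_0$ and $\sigma_0+eE$ are the zero schemes of two sections $v_1,v_0$ of one line bundle, and these sections restrict to the same trivialization on $D$. The argument just given shows that the zero scheme of $sv_1+(1-s)v_0$ lies in $C\times\bb A^1$ and is finite locally free over $B[s]$. Thus
   $$[\cc O_{\sigma_1+er\sigma_0}]=[\cc O_{\sigma_0+eE}]$$
as maps $H(\cc O(C))\to H(B)$. Put $\lambda=\cc O(-E)|_E$. Filtering both sides and using Lemma~\ref{exact} and $\Pic B=0$, we get
   $$[\sigma_1]+er[\sigma_0]=[\sigma_0]+\sum_{i=0}^{e-1}[\lambda^{\otimes i}].$$
The map induced by a vector bundle on $E$ depends only on its class in $K_0(E)$. Since $\dim E\leq d$, we have $(\lambda-1)^{d+1}=0$ in $K_0(E)$. Hence
   $$\sum_{i=0}^{e-1}\lambda^i=\sum_{j=1}^{d+1}\binom ej(\lambda-1)^{j-1}\in mK_0(E).$$
As $mH=0$, it follows that $[\sigma_1]=[\sigma_0]$.
\end{proof}

\begin{thm}\label{tube}
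If $R$ is noetherian and $m$ is invertible in $R$, then $G_q(R)/m\to G^h_q(R)/m$ is a quasi-isomorphism.
\end{thm}

\begin{proof}
Let $H$ be a homology group of $G_q/m$. It is a homotopy functor killed by $m$. Put $B_n=R[x_1,\ldots,x_n]^h$. Then $B_n=B_{n-1}[x_n]^h$ and $\Pic B_n=\Pic k[x_1,\ldots,x_n]=0$. We claim that $H(B_{n-1})\to H(B_n)$ is bijective.

It is injective, because $x_n\mapsto0$ gives a retraction. An element of $H(B_n)$ comes from $H(A)$ for an \'etale $B_{n-1}[x_n]$-algebra $A$ with $\bar A=k[x_1,\ldots,x_n]$. There are two $B_{n-1}$-algebra maps $A\to B_n$: the canonical one, and its composite with $B_n\to B_{n-1}\to B_n$. They are sections of the curve $\spec(A\otimes_{B_{n-1}}B_n)$ over $B_n$. By Proposition~\ref{curve} they induce the same map on $H$, which proves surjectivity.

Thus $G_q(R[\Delta^n])/m\to G_q(R[\Delta^n]^h)/m$ is a quasi-isomorphism for every $n$. Consider the commutative square
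   $$\begin{array}{ccc}
     F_q(R[\Delta^\bullet])&\longrightarrow&F_q(R[\Delta^\bullet]^h)\\
     \downarrow&&\downarrow\\
     \Tot G_q(R[\Delta^\bullet])&\longrightarrow&\Tot G_q(R[\Delta^\bullet]^h).
     \end{array}$$
The vertical maps are quasi-isomorphisms by Lemma~\ref{prism}. The lower map is a quasi-isomorphism modulo $m$, and hence so is the upper one.
\end{proof}

\section{Cancellation}

In this section we carry Voevodsky's cancellation argument~\cite{Voe1} over to henselian simplices. Let $D$ be an $R$-algebra, let $q\geq1$ and let $P\in\cc P_q(D[w^{\pm1}]^h)$. An integer $N\geq2$ is {\it good\/} for $P$ if $\bar P/(w^N-\theta_q)\bar P$ is a finitely generated $\bar D$-module, where $\bar P=P/\mm P$. This condition is preserved by direct sums and by base change in $D$.

\begin{lem}\label{good}
All sufficiently large $N$ are good for $P$. If $N$ is good, then $P/(w^N-\theta_q)P$ is a finitely generated projective $D^h$-module, and its formation commutes with base change in $D$.
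\end{lem}

\begin{proof}
Put $\chi=\det(w^N-\theta_q)$. The cokernel of $w^N-\theta_q$ is killed by $\chi$ and its support is the zero set of $\chi$. So $N$ is good if and only if $\bar D[w^{\pm1}]/(\chi)$ is finite over $\bar D$. This may be checked modulo the nilradical of $\bar D$ and on the pieces of a finite partition of $\spec\bar D$ into open sets. We may thus assume that $\bar P$ has constant rank $r>0$ and that $\det\theta_q=cw^j$ with $c\in\bar D^\times$. For large $N$ the highest term of the Laurent polynomial $\chi$ is $w^{Nr}$ and its lowest term is $\pm cw^j$. Such $N$ are good.

Let $N$ be good. The object $P$ descends to an object $P_A$ over an \'etale $D^h[w^{\pm1}]$-algebra $A$ with $\bar A=\bar D[w^{\pm1}]$. The reduction of $A/(\chi)$ modulo $\mm$ is finite over $\bar D$. By Zariski's main theorem and the lifting of idempotents, $\spec A/(\chi)$ is the disjoint union of a finite $D^h$-scheme and a scheme with empty reduction. After inverting an element of $1+\mm A$ we may assume that $A/(\chi)$ is finite over $D^h$.

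The fibres of $\spec A\to\spec D^h$ are smooth curves, on which $\chi$ has finitely many zeros. So $w^N-\theta_q$ is injective on the fibres of $P_A$, and its cokernel is flat over $D^h$. It is also finitely presented over $D^h$, hence projective. Since $A/(\chi)$ is henselian along $\mm$, it equals $D[w^{\pm1}]^h/(\chi)$, and this cokernel is $P/(w^N-\theta_q)P$. The same remark gives the compatibility with base change.
\end{proof}

Let $B$ be an $R$-algebra. Define $\mu:G^h_{q-1}(B)\to G^h_q(B[w^{\pm1}])$ by extending scalars and putting $\theta_q=w$. It vanishes after the substitution $w=1$.

\begin{thm}\label{cancel}
For $q\geq1$ the natural map and $\mu$ induce quasi-isomorphisms
   $$G_q^h(B)\oplus G^h_{q-1}(B)\to G^h_q(B[w^{\pm1}]),\qquad
     C_q(B)\oplus C_{q-1}(B)\to C_q(B[w^{\pm1}]).$$
\end{thm}

\begin{proof}
Since $G_q^h(\bar B)=G_q(\bar B)$, the second statement follows from the first one for $B$ and $\bar B$. We must show that $\mu$ is injective on homology and that its image contains every class vanishing at $w=1$.

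Repeat the definition of $G^h_q(B[w^{\pm1}])$ using only the objects for which all integers $\geq N$ are good. This gives complexes $G^{(N)}$ with colimit $G^h_q(B[w^{\pm1}])$. By Lemma~\ref{good} the formula
   $$\rho_N(P)=[P/(w^N-1)P]-[P/(w^N-\theta_q)P],$$
in which $\theta_1,\ldots,\theta_{q-1}$ are retained, defines a chain map $\rho_N:G^{(N)}\to G^h_{q-1}(B)$. The map $\mu$ lifts to $G^{(N)}$, and $\rho_N\mu(Q)=N[Q]-(N-1)[Q]=[Q]$. So $\mu$ is injective on homology.

Put $\Lambda=R[w^{\pm1},v^{\pm1}]$ and consider the correspondence $M:\Lambda\cor\Lambda[s]$ given by
   $$M=\Lambda[s][z]/\bigl(z^2-(s(w+v)+(1-s)(1+wv))z+wv\bigr),$$
on which the two variables of the source act by $z$ and $wv/z$. At $s=1$ it is an extension of the substitutions $(w,v)$ and $(v,w)$. At $s=0$ it is an extension of $(1,wv)$ and $(wv,1)$. By Lemma~\ref{exact}, the interchange of $w$ and $v$ acts by $-1$ on those homology classes of $G^h_{q+1}(B[w^{\pm1},v^{\pm1}])$ which vanish at $w=1$ and at $v=1$.

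We may also regard an object of $\cc P_{q+1}$ as a $\Lambda$-module through $(\theta_q,\theta_{q+1})$. Tensor it with $M$ and with the homotopies from the proof of Lemma~\ref{exact}, and apply Lemma~\ref{prism} to $K_0^\oplus(\cc P_{q+1}((-)^h))$. Passing to the direct summand $F_{q+1}$, we see that the interchange of $\theta_q$ and $\theta_{q+1}$ acts by $-1$ on the homology of $G^h_{q+1}$.

Now let $b$ be a cycle of $G^h_q(B[w^{\pm1}])$ whose class vanishes at $w=1$. Let $b_1$ be the cycle of $G^h_{q+1}(B[w^{\pm1},v^{\pm1}])$ obtained from $b$ by putting $\theta_{q+1}=v$. Let $b_2$ be obtained from $b_1$ by making both interchanges. Then $b_1$ and $b_2$ are homologous.

Apply $\rho_N$, formed with respect to $w$ and the $q$-th automorphism. We take $N$ so large that $b$ is a cycle and $b_1-b_2$ is a boundary already at stage $N$. The cycle $b_1$ goes to $\mu(\rho_Nb)$, written in the variable $v$. The $q$-th automorphism of $b_2$ is $w$ and its other data do not involve $w$. So $b_2$ goes to $b$, also written in the variable $v$. Hence $b$ is homologous to $\mu(\rho_Nb)$.
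\end{proof}

\section{Comparison with the residue field}

Let $S^n$ be the semilocalization of $R[\Delta^n]$ at the vertices of the closed fibre $\Delta^n_k$. These rings form a simplicial $R[\Delta^\bullet]$-algebra $S^\bullet$. Write $R(x_1,\ldots,x_n)$ for the local ring of $\bb A^n_R$ at the generic point of the closed fibre. We identify $R[\Delta^n]$ with $R[x_1,\ldots,x_n]$. The first lemma is a form of Suslin's rational contractibility~\cite{Sus}.

\begin{lem}\label{acyclic}
For $q\geq1$ the complex $\Tot C_q(S^\bullet)$ is acyclic.
\end{lem}

\begin{proof}
It suffices to treat $\Tot G_q^h(S^\bullet)$, since $\Tot G_q(\bar S^\bullet)$ is the same complex for the ring $k$. Put $T^n=(S^n)^h$. By Lemma~\ref{prism} for the functor $F_q((-)^h)$, our complex is quasi-isomorphic to $F_q(T^\bullet)$.

For a ring $B$ let $B[s]'$ be the localization of $B[s]$ at the polynomials whose values at $0$ and $1$ are units. The formula
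   $$(P,\theta_1,\ldots,\theta_q)\longmapsto(P\otimes_BB[s]',\,(1-s)\theta_1+s,\,\theta_2,\ldots,\theta_q)$$
defines a natural map $F_q(B)\to F_q(B[s]')$. It is the identity at $s=0$ and zero at $s=1$. The closed points of $T^n$ are the vertices, and there $s_\tau$ takes the values $0$ and $1$. So the substitutions $s\mapsto s_\tau$ extend to maps $T^n[s]'\to T^n$. They give a homotopy between the identity of $F_q(T^\bullet)$ and zero.
\end{proof}

The next lemma adapts the injectivity argument of Voevodsky and Ojanguren--Panin~\cite{OP}.

\begin{lem}\label{inj}
If $H$ is a henselian homotopy functor, then $H(S^n)\to H(R(x_1,\ldots,x_n))$ is injective.
\end{lem}

\begin{proof}
We may assume $n\geq1$. Write $A=R[x_1,\ldots,x_n]$. An element of the kernel comes from a class $\alpha\in H(A[1/f_0])$, where $\bar f_0$ does not vanish at the vertices, and $\alpha$ dies in $H(A[1/f])$ for some $f=f_0f_1$ with $\bar f\neq0$. As $H$ is henselian, we may replace $f_0,f_1$ by any polynomials with the same reductions up to constants. After a change of variables $x_i\mapsto x_i+x_n^{N^i}$ for $i<n$, we may therefore assume that $f_0$ and $f_1$ are monic in $x_n$.

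Put $B=S^n$ and let $a_i\in B$ be the image of $x_i$. Map $A$ to $B[x]$ by $x_n\mapsto x$ and $x_i\mapsto a_i$ for $i<n$. Then $f_0$ and $f$ become monic polynomials in $B[x]$. Each $f_0$-admissible polynomial $P$ gives a class $[P]\alpha\in H(B)$, which is zero if $P$ is $f$-admissible. The polynomial $x-a_n$ is $f_0$-admissible, and $[x-a_n]\alpha$ is the image of $\alpha$ in $H(B)$.

The ring $B[x]/(f)$ is semilocal, so the unit $x-a_n$ of $B[x]/(f_0)$ lifts to a unit $u$ of $B[x]/(f)$. Choose monic polynomials $Q\equiv1$ and $Q'\equiv u$ modulo $f$ with $\deg Q'=\deg Q+1$. Then $(x-a_n)Q\equiv Q'$ modulo $f_0$. Lemma~\ref{monic} gives $[x-a_n]\alpha=[Q']\alpha-[Q]\alpha=0$.
\end{proof}

By an {\it $R$-point\/} we mean a henselian local $R$-algebra $S$ with maximal ideal $\mm S$.

\begin{lem}\label{surj}
Let $H$ be a henselian homotopy functor with values in $\bb Z[1/p]$-modules. Suppose that $H(S)\to H(S[w^{\pm1}])$ is bijective for every $R$-point $S$. Then $H(R)\to H(R(x_1,\ldots,x_n))$ is surjective.
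\end{lem}

\begin{proof}
We claim that $H(S)\to H(S[x,1/f])$ is surjective for every $R$-point $S$ and every monic $f\in S[x]$ of positive degree. The colimit of the rings $S[x,1/f]$ has the same henselization as $S(x)$. So the lemma follows by applying the claim to $S=R(x_1,\ldots,x_i)^h$ for $0\leq i<n$.

We first reduce to the case where $\bar f$ is separable. The radical of $\bar f$ becomes separable over a finite purely inseparable extension of $\bar S$. This extension is the residue field of an $R$-point $S'$ which is free over $S$ of rank a power of $p$: lift the successive equations $z^p=a$. The group $H(S'[x,1/f])$ depends only on the radical of $\bar f$. For every $S$-algebra $B$ the module $B\otimes_SS'$ defines a transfer $H(B\otimes_SS')\to H(B)$. It is natural in $B$, and its composite with restriction is multiplication by the rank. So the claim for $S'$ implies the claim for $S$.

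Assume that $\bar f$ is separable. Then $Z=S[x]/(f)$ is \'etale over $S$ and is a finite product of $R$-points. Until the end of the proof tensor products are over $S$. Fix $\alpha\in H(S[x,1/f])$. For an $S$-algebra $B$ and $u\in GL_r(B\otimes Z)$ put
   $$\langle u\rangle=[P]\alpha-[P_1]\alpha\in H(B),$$
where $P\equiv u$ and $P_1\equiv1$ modulo $f$ are monic of the same degree. By Lemma~\ref{monic} this is independent of the choices and $\langle uu'\rangle=\langle u\rangle+\langle u'\rangle$. It is natural in $B$ and is not changed when $u$ is replaced by $u\oplus1$. Elementary matrices are joined to $1$ over $B[s]$, so $\langle u\rangle$ depends only on the class of $u$ in $K_1(B\otimes Z)$. If $B_1$ is a finite free $B$-algebra and $u_1\in GL_r(B_1\otimes Z)$, then the transfer $H(B_1)\to H(B)$ takes $\langle u_1\rangle$ to the symbol of $u_1$ regarded as a matrix over $B\otimes Z$.

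We show that $\langle u\rangle=0$ for every unit $u$ of $B\otimes Z$. The diagonal is a direct factor of $Z\otimes Z$. Let $w_1$ be the unit of $Z[w^{\pm1}]\otimes Z$ which equals $w$ on the diagonal and $1$ on its complement. The class $\langle w_1\rangle\in H(Z[w^{\pm1}])$ vanishes at $w=1$, so it is zero by hypothesis. Put $B_1=B\otimes Z$, and let $u_1\in(B_1\otimes Z)^\times$ be the image of $w_1$ under the map $Z[w^{\pm1}]\to B_1$ with $w\mapsto u$. Then $\langle u_1\rangle=0$. As an automorphism of the $B\otimes Z$-module $B_1\otimes Z$, the element $u_1$ is the direct sum of $u$ and an identity. Applying the transfer gives $\langle u\rangle=0$.

It follows that for an $f$-admissible polynomial $P\in B[x]$ of degree at least $\deg f$, the class $[P]\alpha$ depends only on the degree. Take $B=S[a,1/f(a)]$, a second copy of $S[x,1/f]$. Then $\alpha=[x-a]\alpha$, and $(x-a)(1+f)$ has the same degree as $1+xf$. Hence
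   $$\alpha=[1+xf]\alpha-[1+f]\alpha.$$
Both polynomials on the right have coefficients in $S$. So $\alpha$ comes from $H(S)$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{fibre}
For every henselian local ring $R$ and every $q\geq0$, the map
   $$G^h_q(R)\otimes\bb Z[1/p]\to G_q(k)\otimes\bb Z[1/p]$$
is a quasi-isomorphism.
\end{thm}

\begin{proof}
We show by induction on $q$, for all $R$ at once, that $C_q(R)[1/p]$ is acyclic. The case $q=0$ is in Lemma~\ref{hens}. Let $q\geq1$ and let $H$ be a homology group of $C_q[1/p]$. For every $R$-point $S$ the complex $C_{q-1}(S)[1/p]$ is acyclic by induction. So $H$ satisfies the hypothesis of Lemma~\ref{surj}, by Theorem~\ref{cancel}. Consider the maps
   $$H(R)\to H(S^n)\to H(R(x_1,\ldots,x_n)).$$
The composite is surjective by Lemma~\ref{surj}, and the second map is injective by Lemma~\ref{inj}. Thus the first map is surjective. It is also injective, because evaluation at a vertex is a retraction.

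We have shown that $C_q(R)[1/p]\to C_q(S^n)[1/p]$ is a quasi-isomorphism for every $n$. Therefore $C_q(R)[1/p]$ is quasi-isomorphic to $\Tot C_q(S^\bullet)[1/p]$, which is acyclic by Lemma~\ref{acyclic}.
\end{proof}

\section{The Grayson tower of a scheme}

\begin{thm}\label{main}
Let $R$ be a henselian local ring with residue field $k$, and let $m$ be invertible in $R$. For every $q\geq0$ the maps
   $$\ZG(q)(R)/m\to\ZG(q)(k)/m,\qquad W^q(R)/m\to W^q(k)/m$$
are equivalences.
\end{thm}

\begin{proof}
The ring $R$ is a filtered colimit of noetherian henselian local $\bb Z[1/m]$-algebras along local homomorphisms, and $G_q$ commutes with filtered colimits. So for the first map we may assume that $R$ is noetherian. Since $m$ is prime to $p$, Theorems~\ref{tube} and~\ref{fibre} apply. The second map is then an equivalence on the layers of the towers. It is an equivalence because the connectivity of $W^j$ tends to infinity with $j$.
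\end{proof}

If $m$ is invertible in $B$, the groups $NK_i(B)$ are uniquely $m$-divisible~\cite{Wei}. Hence
   \begin{equation}\label{kv}
   W^0(B)/m\simeq K_{\geq0}(B)/m.
   \end{equation}
The case $q=0$ of Theorem~\ref{main} therefore recovers the following result, which was not used in the proof.

\begin{coro}[Gabber~\cite{Ga1}]
Under the assumptions of Theorem~\ref{main}, the map $K_{\geq0}(R)/m\to K_{\geq0}(k)/m$ is an equivalence.
\end{coro}

We regard $\ZG(q)$ as a complex of presheaves on affine schemes, and sheafify it to obtain a complex on an arbitrary scheme.

\begin{thm}\label{BL}
On every $\bb Z[1/m]$-scheme $X$ the \'etale sheafification of $\ZG(q)/m$ is naturally quasi-isomorphic to $\mu_m^{\otimes q}$. For every henselian local $\bb Z[1/m]$-algebra $R$ the resulting map
   $$\ZG(q)(R)/m\to\tau^{\leq q}R\Gamma_\et(R,\mu_m^{\otimes q})$$
is a quasi-isomorphism. Consequently $\ZG(q)_\nis/m\simeq\tau^{\leq q}R\epsilon_*\mu_m^{\otimes q}$ on $X$.
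\end{thm}

\begin{proof}
Let $R$ be strictly henselian. By Theorems~\ref{main} and~\ref{suslin} we have $\ZG(q)(R)/m\simeq\bb Z(q)(k)/m$. As $k$ is separably closed, this complex is $\mu_m^{\otimes q}(k)$ in degree zero, and the identification is given by products of classes of weight one~\cite[Theorem~10.3]{MVW}. So the \'etale sheafification of $\ZG(q)/m$ is a single sheaf $\cc L_q$ in degree zero, and the product map $\cc L_1^{\otimes q}\to\cc L_q$ is an isomorphism on stalks.

The determinant of $\theta_1$ defines a natural chain map $G_1(B)\to B_\red^\times$. It is a quasi-isomorphism when $B$ is a field, by Theorem~\ref{suslin} and~\cite[Theorem~4.1]{MVW}. By the Kummer sequence it induces a map $\cc L_1\to\mu_m$, and this is an isomorphism on stalks by Theorem~\ref{main}. Thus $\cc L_q\cong\mu_m^{\otimes q}$.

Now let $R$ be any henselian local $\bb Z[1/m]$-algebra. The complex $\ZG(q)(R)/m$ lies in degrees $\leq q$, so sheafification gives a commutative square
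   $$\begin{array}{ccc}
     \ZG(q)(R)/m&\longrightarrow&\tau^{\leq q}R\Gamma_\et(R,\mu_m^{\otimes q})\\
     \downarrow&&\downarrow\\
     \ZG(q)(k)/m&\longrightarrow&\tau^{\leq q}R\Gamma_\et(k,\mu_m^{\otimes q}).
     \end{array}$$
The left map is a quasi-isomorphism by Theorem~\ref{main}, and the right one because $R$ is henselian. By Theorem~\ref{suslin} the lower map is the comparison map from motivic to \'etale cohomology of the field $k$. It is a quasi-isomorphism by the theorem of Rost and Voevodsky~\cite{Voe2}. Hence so is the upper map. The last assertion follows by taking Nisnevich stalks.
\end{proof}

Let $\bb Z(q)^{\bb A}$ be the $\bb A^1$-invariant motivic complexes of Bachmann, Elmanto and Morrow. By~\cite[Theorem~1.1(4)]{BEM}, on $\bb Z[1/m]$-schemes $\bb Z(q)^{\bb A}/m$ is the cdh-sheafification of the presheaf $\tau^{\leq q}R\Gamma_\et(-,\mu_m^{\otimes q})$. We write $H^i_{\bb A}(X,\bb Z/m(q))$ for its cohomology groups on $X$.

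\begin{thm}\label{ss}
Let $X$ be a noetherian $\bb Z[1/m]$-scheme of finite dimension.

$(1)$ There are natural isomorphisms $H^i_\cdh(X,\ZG(q)/m)\cong H^i_{\bb A}(X,\bb Z/m(q))$. The cdh-sheafified Grayson tower produces a strongly convergent spectral sequence
   $$E_2^{ij}=H^{i-j}_{\bb A}(X,\bb Z/m(-j))\Longrightarrow K_{-i-j}(X;\bb Z/m),\quad j\leq0.$$

$(2)$ If $X$ is regular, the Nisnevich sheafified Grayson tower produces a strongly convergent spectral sequence
   $$E_2^{ij}=H^{i-j}_\nis(X,\tau^{\leq-j}R\epsilon_*\mu_m^{\otimes(-j)})\Longrightarrow K_{-i-j}(X;\bb Z/m),\quad j\leq0.$$
\end{thm}

\begin{proof}
The cdh topology is finer than the Nisnevich topology, so Theorem~\ref{BL} identifies the layers in both cases. Both topologies have cohomological dimension at most $\dim X$, and $W^q$ is $(q-1)$-connected. This gives strong convergence.

By~\eqref{kv} the abutment is computed by the sheafification of $K_{\geq0}/m$. For regular $X$ the Nisnevich sheafification of $K_{\geq0}$ is $K$~\cite{TT}. For arbitrary $X$ its cdh-sheafification is homotopy $K$-theory $KH$~\cite{KST}, and $KH/m\simeq K/m$ on $\bb Z[1/m]$-schemes~\cite{Wei2}.
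\end{proof}

Suppose that $X$ is smooth over a Dedekind scheme and that $m$ is invertible on $X$. By Geisser's theorem~\cite{Ge}, Bloch's cycle complexes modulo $m$ are the same truncations of \'etale cohomology. So in this case Theorem~\ref{BL} identifies the Nisnevich hypercohomology of $\ZG(q)/m$ with higher Chow groups with coefficients $\bb Z/m$.

\section{Concluding remarks}

Grayson's proposal concerns integral coefficients, and the present paper settles only its finite-coefficient part away from the residue characteristics. Three things are not proved here.

\begin{itemize}
\item[$\diamond$] We do not treat coefficients $\bb Z/p$ in residue characteristic $p$. Proposition~\ref{curve} fails there. For $R=\bb Z_p$ and the homotopy functor $H(B)=B_\red^\times/p$, the class of $1+px$ in $H(R[x]^h)$ does not come from $H(R)$.

\item[$\diamond$] We do not treat rational coefficients. Theorem~\ref{fibre} holds rationally, but the passage from henselian to algebraic simplices in Theorem~\ref{tube} needs torsion.

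\item[$\diamond$] The comparison is local for the Nisnevich topology. We do not know whether the quasi-isomorphism of Theorem~\ref{BL} holds for every local $\bb Z[1/m]$-algebra.
\end{itemize}

\end{document}
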